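\documentclass[11pt,reqno]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{conjecture}[equation]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\BB}{\mathbb B}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\sS}{\mathsf S}
\newcommand{\one}{\mathbf 1}
\newcommand{\Op}{\operatorname{Op}}
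\newcommand{\mx}[1]{[\![#1]\!]}

\begin{document}
\title[The multi-parameter Furstenberg--Bergelson--Leibman conjecture]{The multi-parameter Furstenberg--Bergelson--Leibman conjecture for a single function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T_1,\dots,T_d$ be measure-preserving transformations that generate a nilpotent group of any step, and let $P_1,\dots,P_d$ be integer polynomials in any number of variables. We prove that for $f\in L^p$, $1<p<\infty$, the averages of $f(T_1^{P_1(m)}\cdots T_d^{P_d(m)}x)$ over rectangles converge almost everywhere and in norm as the sides tend to infinity independently. The associated maximal operator is bounded on $L^p$, uniformly in the coefficients. This settles the linear case of the multi-parameter Furstenberg--Bergelson--Leibman conjecture. The proof combines a Weyl inequality for unitary representations, a substitute for the Ionescu--Wainger theorem that needs no commutativity, and a circle method that approximates only the longest of the averages.
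\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{A brief history}
Birkhoff's ergodic theorem has been extended in three directions. Dunford \cite{D} and Zygmund \cite{Z} replaced intervals by rectangles whose sides grow independently. Bourgain \cite{B}, answering a question of Bellow and Furstenberg, replaced linear orbits by polynomial ones. Bergelson and Leibman \cite{BL} singled out nilpotent groups as the natural setting for non-commuting transformations, and showed that convergence can fail for solvable groups.

The three directions meet in the averages
\begin{equation}\label{avg}
A_Mf(x):=\EE_{m\in[M_1]\times\dots\times[M_k]}f\big(T_1^{P_1(m)}\cdots T_d^{P_d(m)}x\big),\qquad M\in\ZZ_+^k,
\end{equation}
where $[N]:=\{1,\dots,N\}$ and $\EE$ denotes the mean. Bourgain, Mirek, Stein and Wright \cite[Section 1.3]{BMSW} stated the Furstenberg--Bergelson--Leibman conjecture in multi-parameter form. For a single function it reads as follows.

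\begin{conjecture}\label{conj}
Suppose that $T_1,\dots,T_d$ are invertible measure-preserving transformations of a probability space which generate a nilpotent group, and that $P_1,\dots,P_d\in\ZZ[\mathrm m_1,\dots,\mathrm m_k]$. Then for bounded $f$ the averages \eqref{avg} converge almost everywhere as $\min_iM_i\to\infty$.
\end{conjecture}

The main theorem of \cite{BMSW} is the case $d=1$. Hejna-\L y\.zwa, Kim, Langowski, Mirek, Song and Wright \cite{HKLMSW} recently treated commuting transformations. Ionescu, Magyar, Mirek and Szarek \cite{IMMS} treated groups of step two when $k=1$. We remove all of these restrictions.

\begin{theorem}\label{thm:conj}
Conjecture \ref{conj} holds for every number of parameters and every step of nilpotency.
\end{theorem}

\subsection{Statement of the main results}
Theorem \ref{thm:conj} is contained in the following result.

\begin{theorem}\label{thm:main}
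Let $T_1,\dots,T_d$ be invertible measure-preserving transformations of a $\sigma$-finite measure space $(X,\mu)$ which generate a nilpotent group of step at most $s$. Let $P_1,\dots,P_d\in\ZZ[\mathrm m_1,\dots,\mathrm m_k]$ and $f\in L^p(X)$.
\begin{itemize}
\item[(i)] (Mean ergodic theorem) For $1<p<\infty$, $A_Mf$ converges in $L^p(X)$ as $\min_iM_i\to\infty$.
\item[(ii)] (Pointwise ergodic theorem) For $1<p<\infty$, $A_Mf$ converges almost everywhere as $\min_iM_i\to\infty$.
\item[(iii)] (Maximal ergodic theorem) For $1<p\le\infty$,
\[
\big\|\sup_{M\in\ZZ_+^k}|A_Mf|\big\|_{p}\le C\|f\|_{p},
\]
where $C$ depends only on $p,d,k,s$ and the degrees of the polynomials.
\end{itemize}
\end{theorem}

We make three remarks.
\begin{enumerate}
\item[1.] The range of $p$ is sharp. Convergence fails on $L^1$ already for $T^{m^2}$, see \cite{BM}.
\item[2.] The papers \cite{BMSW,HKLMSW} deduce convergence from oscillation inequalities. We deduce it from an approximation in the maximal norm, and we do not prove an oscillation inequality.
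\item[3.] Part (iii) applies to discrete Radon transforms that are not translation invariant, as follows.
\end{enumerate}

\begin{corollary}\label{cor:radon}
For $x\in\ZZ^d$ and $m\in\ZZ^k$ let
\[
\Phi_m(x):=\big(x_1+R_1(m),\ x_2+R_2(x_1,m),\ \dots,\ x_d+R_d(x_1,\dots,x_{d-1},m)\big),
\]
where the $R_i$ are arbitrary integer polynomials. Then $f\mapsto\sup_M\EE_{m\in[M_1]\times\dots\times[M_k]}|f\circ\Phi_m|$ is bounded on $\ell^p(\ZZ^d)$ for $1<p\le\infty$, uniformly in the coefficients.
\end{corollary}

\subsection{Earlier work on the Furstenberg--Bergelson--Leibman conjecture}
\begin{enumerate}
\item[1.] For commuting transformations and $M_1=\dots=M_k$, Theorem \ref{thm:main} is due to Mirek and Trojan \cite{MT}. The multi-parameter theorems \cite{BMSW,HKLMSW}, and the related work \cite{KS} on singular sums, rest on the Fourier transform on $\ZZ^d$.
\item[2.] For step two and one parameter, maps of degree at most two were studied in \cite{MSW,IMSW}, and general polynomial sequences in \cite{IMW,IMMS}. In \cite{IMMS} the linear case for all steps is named as the primary goal, and a nilpotent Weyl inequality as the missing tool.
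\item[3.] For $k\ge2$ and non-commuting transformations, the only cases we know of are those in which \eqref{avg} factors into one-parameter averages. See \cite{D,Z} and the observation of Wierdl recorded in \cite{HKLMSW}. Beyond these, Theorem \ref{thm:main} appears to be new even for the Heisenberg group with $k=p=2$.
\item[4.] For products of several functions, norm convergence is due to Walsh \cite{W}, and pointwise results include \cite{KMT,KMPWW}. We do not consider such averages.
\end{enumerate}

\subsection{Overview of the paper}
Sections \ref{s:not} and \ref{s:red} reduce Theorem \ref{thm:main} to Theorem \ref{thm:model}, which is proved by induction on $k$, starting from $k=0$. Suppose that $M_k$ is the longest side. We approximate the average in $m_k$ and leave the average in $m'=(m_1,\dots,m_{k-1})$ untouched. The latter remains a positive operator, controlled by the induction hypothesis, and it is never commuted with anything. The task is to find an approximation whose dependence on $m'$ is simple. There are four ingredients.
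\begin{itemize}
\item[(i)] Section \ref{s:weyl} proves a Weyl inequality for unitary representations of nilpotent groups, on boxes with unrelated sides. As in \cite{IMW,IMMS} we use high powers of $A^*A$, but we difference the operators themselves rather than their kernels.
\item[(ii)] Section \ref{s:real} shows that a kernel with small operator norm has a small multi-parameter maximal function. The method is that of Ricci and Stein \cite{RS}; see also \cite{Ch,SS}.
\item[(iii)] Section \ref{s:arith} shows that a maximal inequality which holds uniformly along progressions survives the insertion of arithmetic weights. The denominators are those of Ionescu and Wainger \cite{IW}, and the profinite viewpoint comes from \cite{KMT,Tao}. The key lemma is related to Rosenthal inequalities for $U$-statistics \cite{GLZ} and to global hypercontractivity \cite{KLLM}.
\item[(iv)] Section \ref{s:circle} contains the circle method. Its main step, Proposition \ref{prop:trans}, compares the major arcs for a fixed value of a short variable with major arcs that are common to all its values. This corresponds to the change of scale in \cite{BMSW} and to the rigidity of major arcs in \cite{HKLMSW}. We use shifted maximal functions as in \cite{IMMS}, and we pass from $L^2$ to $L^p$ by a splitting of the kind used in \cite{B,IMSW}.
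\end{itemize}

\section{Notation and standard tools}\label{s:not}

\subsection{Basic notation}
We write $\NN=\{0,1,\dots\}$. The letters $C,c$ denote positive constants that may change from line to line. A \emph{dyadic box} $J=J_1\times\dots\times J_r$ is a product of intervals $[a2^{-l},(a+1)2^{-l})$, and $|J|$ is its volume. For $j\in\NN^r$ we let $2^jJ$ be the set of integer points of $\prod_i2^{j_i}J_i$. We only use those $j$ for which the \emph{sides} $2^{j_i}|J_i|$ are at least $1$. The profinite integers $\widehat\ZZ$ carry Haar probability measure and serve only to average periodic functions.

\subsection{Admissible lattices}
Fix the step $s$, and let $M_s$ be a common denominator of the coefficients in the Baker--Campbell--Hausdorff formula up to order $s$. An \emph{admissible lattice} is a Lie ring $\Lambda\cong\ZZ^D$ of step at most $s$ such that $[\Lambda,\Lambda]\subseteq M_s\Lambda$. The product
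\[
x\cdot y=x+y+\tfrac12[x,y]+\cdots
\]
is a polynomial with integer coefficients, and it makes $\Lambda$, $\Lambda\otimes\RR$ and $\widehat\Lambda:=\Lambda\otimes\widehat\ZZ$ into groups. The identity is $0$, and the $a$-th power of $x$ is $ax$. Each $q\Lambda$ is a normal subgroup whose cosets are the additive cosets. A \emph{polynomial map} $\ZZ^k\to\Lambda$ is a polynomial with coefficients in $\Lambda$.

For a finite set $\fB$, let $\Lambda(\fB)$ be the free nilpotent Lie ring of step $s$ on generators $X_\beta$, $\beta\in\fB$, with its bracket multiplied by $M_s$. Put $G(\fB):=\Lambda(\fB)\otimes\RR$. Any choice of images of the $X_\beta$ in an admissible lattice $\Lambda$, or in $\Lambda\otimes\RR$, extends to an additive map on $\Lambda(\fB)$ which is also a group homomorphism. For $t\in\ZZ^{\fB}$, let $y\mapsto2^t\circ y$ be the automorphism of $G(\fB)$ that multiplies $X_\beta$ by $2^{t_\beta}$.

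Fix a basis $Y_1,\dots,Y_D$ of $\Lambda(\fB)$ that contains the generators, is homogeneous for these dilations, and is ordered by bracket length. It determines a Euclidean norm $|y|$ and a Haar measure on $G(\fB)$. The \emph{Malcev coordinates} $z$ of $y$ are defined by $y=(z_1Y_1)\cdots(z_DY_D)$. This change of coordinates is triangular. Both it and its inverse are integer polynomial maps that preserve Haar measure and commute with the dilations.

\subsection{Kernels}
If $\Lambda$ acts on $X$ by measure-preserving transformations, we put $\pi(y)f(x):=f(y^{-1}x)$. Convolution is given by $\nu*\theta(y):=\int\theta(x^{-1}\cdot y)\,d\nu(x)$. For a measure or a density $\theta$ on $G(\fB)$, let $\theta_t$ be its image under $y\mapsto2^t\circ y$. For a compactly supported density $\theta$ and a periodic function $w$ on $\Lambda(\fB)$, define
\[
\Op_t(\theta,w):=\sum_{y\in\Lambda(\fB)}\theta_t(y)w(y)\pi(y).
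\]

\subsection{Classical ergodic theorems}
The operator
\[
\cM f:=\sup_{N\in\NN^D}\EE_{|z_i|\le N_i}\pi(z_1Y_1)\cdots\pi(z_DY_D)|f|
\]
is dominated by a composition of one-dimensional maximal operators, so it is bounded on $L^p$ for $p>1$. If $\theta$ is supported in $\{|y|\le R\}$, $R\ge1$, and $t\in\NN^\fB$, then
\begin{equation}\label{crude}
|\Op_t(\theta,w)f|\lesssim R^C\|\theta\|_\infty\|w\|_\infty\,\cM f.
\end{equation}
Let $T$ be a single transformation, and let $J\subseteq[-R,R]$ be a dyadic interval with $|J|\ge1/R$, $R\ge2$. The shifted maximal inequality \cite[Theorem 4.1]{Mu} and transference \cite{Cal} give
\begin{equation}\label{shift}
\big\|\sup_j\EE_{z\in2^jJ}|f\circ T^z|\big\|_p\lesssim_p(\log R)\|f\|_p,\qquad1<p<\infty.
\end{equation}

\begin{lemma}\label{lem:DZ}
Let $w$ be periodic and $f\in L^2(X)$. There is $f_w\in L^2(X)$ such that, almost everywhere, $\Op_t(\theta,w)f\to(\int\theta)f_w$ as $\min t\to\infty$. The convergence is uniform over any bounded equicontinuous family of densities $\theta$ with a common compact support.
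\end{lemma}
\begin{proof}
Use Malcev coordinates. If $\theta$ is the indicator of a box and $w$ is the indicator of a residue class, then the operator is, up to normalization, a product of one-dimensional ergodic averages. The theorem of Dunford and Zygmund \cite{D,Z} applies to it. In general, approximate $\theta$ uniformly by step functions and use \eqref{crude}.
\end{proof}

\section{Reduction to admissible lattices: Proof of Theorem \ref{thm:main}}\label{s:red}

The induction requires small boxes that are far from the origin.

\begin{theorem}\label{thm:model}
Let an admissible lattice $\Lambda$ act on $X$, let $g:\ZZ^k\to\Lambda$ be a polynomial map, and let $I\subseteq[0,1)^k$ be a dyadic box.
\begin{itemize}
\item[$(\mathrm a_k)$] For $1<p\le\infty$ and $\varepsilon>0$,
\[
\big\|\sup_j\EE_{m\in2^jI}\pi(g(m))|f|\big\|_p\le C|I|^{-\varepsilon}\|f\|_p,\qquad C=C(p,\varepsilon,k,s,\deg g).
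\]
\item[$(\mathrm b_k)$] For $f\in L^2(X)$, the averages $\EE_{m\in2^jI}\pi(g(m))f$ converge almost everywhere as $\min j\to\infty$, and the limit does not depend on $I$.
\end{itemize}
\end{theorem}

\begin{remark}\label{rem:prog}
Both statements pass to progressions.
\begin{enumerate}
\item[1.] Suppose that $m$ is restricted to a class $a$ modulo $q$, and $j$ to those values for which all sides are at least $q$. Then $(\mathrm a_k)$ still holds, uniformly in $a$ and $q$. Indeed, write $m=a+q\tilde m$ with $0\le a_i<q$, and let $2^l\le q<2^{l+1}$. Then $2^{l-j_i}\tilde m_i$ lies in a subinterval of $[0,1)$ of length at most $2|I_i|$ that is independent of $j$. Three dyadic intervals of length $|I_i|$ cover it. The same argument applies to \eqref{shift}.
\item[2.] Statement $(\mathrm b_k)$ implies convergence of the averages over $\prod_i[0,M_i)$ as $\min_iM_i\to\infty$. Indeed, we may take $f\ge0$. If $2^{j_i-1}<M_i\le2^{j_i}$, this rectangle lies between two unions of sets $2^jI$, with $I$ cubes of side $2^{-l}$, whose sizes have ratio $1+O(2^{-l})$. Applying this to $g(a+qm)$ and using inclusion--exclusion, we see that $(\mathrm b_k)$ also holds with $m$ restricted to a residue class.
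\end{enumerate}
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Write $P_i=\sum_\alpha c_{i\alpha}m^\alpha$ and let $\fB$ be the set of pairs $(i,\alpha)$ with $|\alpha|\le\deg P_i$. The subgroup $\Gamma$ of $\Lambda(\fB)$ generated by the $X_{i\alpha}$ is the free nilpotent group of step $s$. It acts on $X$ by $X_{i\alpha}\mapsto T_i^{c_{i\alpha}}$. The induced action of $\Lambda(\fB)$ lives on a countable union of copies of $X$, one of which is the original $\Gamma$-space. Extend $f$ by zero to the other copies.

The transformation in \eqref{avg} is the action of $\gamma(m)=\prod_i\prod_\alpha(m^\alpha X_{i\alpha})$. Apply Theorem \ref{thm:model} to $g(m)=-\gamma(m_1+1,\dots,m_k+1)$. Part (iii) follows from $(\mathrm a_k)$ with $I=[0,1)^k$. Part (ii) holds on $L^2\cap L^p$ by Remark \ref{rem:prog}, and then on $L^p$ by (iii). Part (i) follows by dominated convergence.
\end{proof}

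\begin{proof}[Proof of Corollary \ref{cor:radon}]
Let $T_{i,\gamma}$ add to $x_i$ a monomial $x^\gamma$ in $x_1,\dots,x_{i-1}$. Updating the coordinates in the order $d,d-1,\dots,1$ expresses $\Phi_m$ as a product of polynomial powers of finitely many $T_{i,\gamma}$. Give the variables rapidly increasing weights. The group generated by these $T_{i,\gamma}$ then acts faithfully, by unitriangular matrices, on the polynomials of bounded weighted degree. Hence it is nilpotent, and Theorem \ref{thm:main}(iii) applies.
\end{proof}

\section{Weyl's inequality for unitary representations}\label{s:weyl}

Let $\fA\subset\NN^r\setminus\{0\}$ be finite, $\Lambda=\Lambda(\fA)$ and $h(m):=\sum_{\alpha\in\fA}m^\alpha X_\alpha$. For $j\in\NN^r$ put
\begin{equation}\label{tj}
N_i:=2^{j_i},\qquad t(j):=(\langle\alpha,j\rangle)_{\alpha\in\fA},\qquad|y|_j:=|2^{-t(j)}\circ y|.
\end{equation}
Thus $h(N_1u_1,\dots,N_ru_r)=2^{t(j)}\circ h(u)$.

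\begin{theorem}\label{thm:weyl}
There is $C=C(\fA,s)$ with the following property. Let $\pi$ be a unitary representation of $\Lambda$, let $\BB\subseteq\prod_i[-N_i,N_i]$ be a box of integer points, and put
\[
A:=(N_1\cdots N_r)^{-1}\sum_{m\in\BB}\pi(h(m)).
\]
If $0<\delta<1/2$ and $\min N_i\ge\delta^{-C}$, then $A$ is within $\delta$, in operator norm, of a sum of at most $\delta^{-C}$ operators $R$. For each of them there is an integer $1\le q_R\le\delta^{-C}$ such that
\begin{equation}\label{flat}
\|R\|\le C,\qquad\|R(\pi(y)-1)\|\le\delta^{-C}|y|_j\quad\text{for all }y\in q_R\Lambda.
\end{equation}
\end{theorem}

\begin{proof}
Give $X_\alpha$ the weight $|\alpha|$, and let $\Lambda_\ell$ be spanned by the homogeneous elements of weight at least $\ell$. These are normal subgroups, and $\Lambda_\ell$ is central modulo $\Lambda_{\ell+1}$. Let $(W_\ell)$ be the assertion of the theorem with $y$ restricted to $q_R\Lambda_\ell$. It is trivial when $\Lambda_\ell=0$, and $(W_1)$ is the theorem. We assume $(W_{\ell+1})$ and prove $(W_\ell)$. Throughout, $\min N_i$ may be taken larger than every power of $1/\delta$ that occurs.

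\smallskip\noindent\textbf{Step 1.} Consider the map of $2Dr$ variables
\[
\Psi(m):=h(m^1)^{-1}\cdot h(m^2)\cdots h(m^{2D-1})^{-1}\cdot h(m^{2D}).
\]
Each variable inherits a scale, which we still call $N_i$. Write $\sum^*$ for a sum divided by the product of all these scales. Then $(A^*A)^D=\sum^*_{m\in\BB^{2D}}\pi(\Psi(m))$.

Put $\partial_{i,x}\Psi(m):=\Psi(m)^{-1}\cdot\Psi(m+xe_i)$. An $\ell$-fold difference of $\Psi$ is a polynomial map in $(m,x_1,\dots,x_\ell)$ that vanishes whenever some $x_a$ does. Its component of weight $b$ is homogeneous of degree $b$. Therefore
\begin{equation}\label{Zdef}
\partial_{i_\ell,x_\ell}\cdots\partial_{i_1,x_1}\Psi(m)\equiv x_1\cdots x_\ell\,Z\pmod{\Lambda_{\ell+1}}
\end{equation}
for an element $Z=Z_{i_1,\dots,i_\ell}\in\Lambda$ of weight $\ell$. It satisfies $2^{t(j)}\circ Z=N_ZZ$, where $N_Z:=N_{i_1}\cdots N_{i_\ell}$.

We claim that these elements span the part of $\Lambda\otimes\QQ$ of weight $\ell$. Write $\partial_{i,x}\Psi(m)=x\,\omega_i(m)+O(x^2)$, so that the $\omega_i$ are the logarithmic derivatives of $\Psi$. The component of $\omega_{i_1}$ of weight $\ell$ is a form of degree $\ell-1$. Comparing the terms of \eqref{Zdef} that are linear in $x_1$, we see that $Z$ is the partial derivative of this form in the directions $i_2,\dots,i_\ell$. So it suffices to show that the values of the $\omega_i$ span $\Lambda\otimes\RR$.

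Let $V_a$ be the corresponding span for the product of the first $a$ factors of $\Psi$. Then $V_{a+1}\supseteq\operatorname{Ad}(h(u))^{\pm1}V_a$ for all real $u$, with a sign depending on $a$. In particular the $V_a$ increase, so $V_a=V_{a+1}$ for some $a\le D$. This space is invariant under $\operatorname{Ad}h(u)$, hence under its logarithm $\operatorname{ad}h(u)$, hence under every $\operatorname{ad}X_\alpha$. It is therefore an ideal. It contains $V_1$, so $h$ is constant modulo this ideal. Thus it contains every $X_\alpha$, and the claim follows.

\smallskip\noindent\textbf{Step 2.} Fix one of the elements $Z$. Let $\mathfrak n$ be the set of $\xi\in\RR/\ZZ$ at distance more than $\delta^{-C_1}/N_Z$ from all fractions with denominator at most $\delta^{-C_1}$. In this step and the next we prove that, if $C_1$ is large,
\begin{equation}\label{oneminor}
\|Af\|\le\delta\quad\text{for every unit vector $f$ whose spectral measure for $\pi(Z)$ is carried by $\mathfrak n$.}
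\end{equation}

Suppose not. By Jensen's inequality $\|A(A^*A)^Df\|\ge\delta^{2D+1}$. Applying $(W_{\ell+1})$ to the first factor, we find $R$ and $q=q_R\le\delta^{-C}$ with $\|R(A^*A)^Df\|\ge\delta^C$. Let $U_\eta$ be the mean of $\pi(y)$ over $y\in q\Lambda_{\ell+1}$ with $|y|_j\le\eta$. Since $\|R(1-U_\eta)\|\le\delta^{-C}\eta$, we obtain
\begin{equation}\label{large}
\Big\|U_\eta\,{\sum_{m\in\BB'}}^{\!*}\pi(\Phi(m))f\Big\|\ge\delta^C\quad\text{for some }\eta\ge\delta^C,
\end{equation}
with $\Phi=\Psi$ and $\BB'=\BB^{2D}$.

Put $U_\eta^g:=\pi(g)^{-1}U_\eta\pi(g)$. Conjugation by $g\in\Lambda$ is linear and preserves $q\Lambda_{\ell+1}$. Let $|g|_j,|g'|_j\lesssim1$ and $q/\min N_i\le\eta'\le\eta\le1$. Counting lattice points near the boundary of an ellipsoid gives
\begin{equation}\label{Uprop}
\|U_\eta^g-U_\eta^{g'}\|\lesssim|g-g'|_j+\eta'/\eta,\qquad
\|U_\eta^g(\pi(y)-1)\|\lesssim\eta'/\eta\quad(y\in q\Lambda_{\ell+1},\ |y|_j\le\eta').
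\end{equation}

Suppose now that \eqref{large} holds, where $\Phi$ is $\Psi$ or an iterated difference of $\Psi$ with steps $|x_a|\le2N_{i_a}$. By homogeneity, $2^{-t(j)}\circ\Phi(m)$ is a bounded Lipschitz function of $(m_i/N_i)_i$. Fix a direction $i$. Apply the triangle and Cauchy--Schwarz inequalities in the other variables and expand the square. This gives
\[
\delta^C\lesssim\EE_{|x|\le2N_i}\Big|{\sum_{m\in\BB'\cap(\BB'-xe_i)}}^{\hspace{-6mm}*}\hspace{4mm}\big\langle(U_\eta^{\Phi(m)})^2\,\pi(\partial_{i,x}\Phi(m))f,f\big\rangle\Big|.
\]
Split the range of $m$ into $\delta^{-C'}$ boxes. If $C'$ is large, then by \eqref{Uprop} we may replace $U_\eta^{\Phi(m)}$ on each box by a constant operator $U_\eta^g$. By \eqref{Uprop} again we may replace $U_\eta^g$ by $U_\eta^gU_{\eta'}$, where $\eta'$ is a higher power of $\delta$. Now pigeonhole. For a proportion at least $\delta^C$ of the $x$, inequality \eqref{large} holds for $\partial_{i,x}\Phi$, with $\eta'$ in place of $\eta$, a larger $C$, and a box depending on $x$.

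\smallskip\noindent\textbf{Step 3.} Apply this in the directions $i_1,\dots,i_{\ell-1}$. Then \eqref{large} holds for $\Phi_x:=\partial_{i_{\ell-1},x_{\ell-1}}\cdots\partial_{i_1,x_1}\Psi$ and a proportion at least $\delta^C$ of the tuples $x$. By \eqref{Zdef},
\[
\Phi_x(m+qze_{i_\ell})=\zeta\cdot\Phi_x(m)\cdot(qzx_1\cdots x_{\ell-1}Z),\qquad\zeta\in q\Lambda_{\ell+1},\quad|\zeta|_j\lesssim qz/N_{i_\ell},
\]
for $0\le qz\le N_{i_\ell}$. Shift $m$ by $qze_{i_\ell}$ in \eqref{large} and average over $0\le z<\delta^{C'}N_{i_\ell}$. If $C'$ is large, the box barely changes and $U_\eta$ absorbs $\pi(\zeta)$. Hence
\[
\EE_x\big\|\EE_z\pi(qzx_1\cdots x_{\ell-1}Z)f\big\|^2\ge\delta^C.
\]
By the spectral theorem there is $\xi\in\mathfrak n$ such that $\|qx_1\cdots x_{\ell-1}\xi\|_{\RR/\ZZ}\le\delta^{-C}/N_{i_\ell}$ for a proportion at least $\delta^C$ of the $x$.

We use Vinogradov's lemma \cite[Lemma 3.2]{GT}. If $\|x\xi\|_{\RR/\ZZ}\le\varepsilon$ for at least $\rho N$ integers $|x|\le N$, where $\varepsilon\le c\rho$ and $N\ge C/\rho$, then $\|q'\xi\|_{\RR/\ZZ}\lesssim\rho^{-C}\varepsilon/N$ for some $1\le q'\lesssim\rho^{-C}$. Apply it to $x_{\ell-1},\dots,x_1$ in turn, pigeonholing $q'$ each time. We obtain $1\le q''\le\delta^{-C}$ with $\|q''\xi\|_{\RR/\ZZ}\le\delta^{-C}/N_Z$. The constant does not depend on $C_1$, so this contradicts $\xi\in\mathfrak n$ when $C_1$ is large. This proves \eqref{oneminor}.

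\smallskip\noindent\textbf{Step 4.} Among the elements $Z$ choose a rational basis $Z_1,\dots,Z_b$ of the part of weight $\ell$. Let $0\le\chi_i\le1$ be a sum of disjointly supported smooth bumps of width $\simeq\delta^{-C_1}/N_{Z_i}$, centered at the fractions with denominator at most $\delta^{-C_1}$, such that $1-\chi_i$ vanishes outside the set $\mathfrak n$ for $Z_i$. We regard $\chi_i$ as a function of $\pi(Z_i)$. By \eqref{oneminor}, $\|A-A\chi_1\cdots\chi_b\|\le b\delta$.

Expand $A$ in this product by $(W_{\ell+1})$, and expand each $\chi_i$ into its bumps. Up to an error $O(\delta)$ we obtain $\delta^{-C}$ operators of bounded norm, each of the form
\[
R\sum_{x\in\ZZ^b}\prod_i\big(L_i^{-1}\phi(x_i/L_i)e^{-2\pi\mathrm i\xi_ix_i}\big)\,\pi(x_1Z_1)\cdots\pi(x_bZ_b).
\]
Here $\phi$ is a fixed Schwartz function, $L_i=\delta^{C_1}N_{Z_i}$, and the $\xi_i$ are among the above fractions.

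Let $q$ be the product of $q_R$, the denominators of the $\xi_i$, and the index of $\sum_i\ZZ Z_i$ in $\Lambda_\ell/\Lambda_{\ell+1}$. If $y\in q\Lambda_\ell$ and $|y|_j\le1$, then
\[
(x_1Z_1)\cdots(x_bZ_b)\cdot y=\zeta\cdot((x_1+y_1)Z_1)\cdots((x_b+y_b)Z_b).
\]
The $y_i$ are integers divisible by $q_R$ and by the denominators of the $\xi_i$, and $|y_i|\lesssim N_{Z_i}|y|_j$. Moreover $\zeta\in q_R\Lambda_{\ell+1}$ and $|\zeta|_j\lesssim|y|_j(1+\sum_i|x_i|/N_{Z_i})^C$. The operator $R$ absorbs $\pi(\zeta)$, and the smooth weight absorbs the shift of $x$, with total error at most $\delta^{-C}|y|_j$. This gives \eqref{flat}, which is trivial for $|y|_j>1$. Hence $(W_\ell)$ holds.
\end{proof}

\begin{corollary}\label{cor:real}
Let $\Psi:\RR^r\to G(\fB)$ be a polynomial with $\Psi(0)=0$ such that each $X_\beta$ is, up to sign, one of its coefficients. Let $\chi$ be a function on a box in $[-1,1]^r$ whose supremum and Lipschitz constant are at most $W$, and let $\nu$ be the image of $\chi(u)\,du$ under $\Psi$. Then for every strongly continuous unitary representation $\pi$ of $G(\fB)$,
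\[
\|\pi(\nu)(\pi(y)-1)\|+\|(\pi(y)-1)\pi(\nu)\|\lesssim W|y|^c,\qquad y\in G(\fB).
\]
The constants depend only on $r$, $s$ and $\deg\Psi$.
\end{corollary}
\begin{proof}
The map $\Psi$ is the image of $h$ under a homomorphism $G(\fA)\to G(\fB)$, which has a section of the form $X_\beta\mapsto\pm X_\alpha$. So we may assume that $\Psi=h$.

Let $\chi=1$ first. Apply Theorem \ref{thm:weyl} to the representation $y\mapsto\pi(2^{-t(j)}\circ y)$ and let $\min j\to\infty$. The operators $A$ converge strongly to $\pi(\nu)$. The sets $2^{-t(j)}\circ(\lfloor\delta^{-C}\rfloor!\,\Lambda)$ become dense. Hence $\|\pi(\nu)(\pi(y)-1)\|\le2\delta+\delta^{-2C}|y|$, and we optimize in $\delta$. A general $\chi$ is approximated by a step function on cubes of side $|y|^{c'}$. The second bound follows by taking adjoints.
\end{proof}

\section{Real-variable estimates}\label{s:real}

Partition $\fB$ into \emph{blocks} $\fB_1,\dots,\fB_L$, and identify $\tau\in\ZZ^L$ with the element of $\ZZ^\fB$ that equals $\tau_i$ on $\fB_i$. Let $\mathrm r_i$ be the endomorphism of $G=G(\fB)$ that kills the generators in $\fB_i$ and fixes the others. It acts on measures by push-forward, and $|2^{-le_i}\circ y-\mathrm r_iy|\lesssim2^{-l}|y|$ for $l\ge0$. In this section $\|\nu\|$ is the norm of $F\mapsto\nu*F$ on $L^2(G)$.

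A measure is \emph{tame of size $W$} if it is a sum of $O(1)$ images $\Psi_*(\chi\,du)$. Here $\chi$ is as in Corollary \ref{cor:real}, $\Psi(0)=0$, and the number of variables, the degree and the coefficients of $\Psi$ are bounded. The measure \emph{contains} a block if, in every summand, each generator of that block is, up to sign, a coefficient of $\Psi$.

\begin{lemma}\label{lem:orth}
Let $\nu$ and $b$ be tame of size $W$, and let $\tau,\tau'\in\ZZ^L$ with $\tau_i\ge\tau_i'$. Suppose that $b$ contains all blocks, that $\mathrm r_ib=0$, and that $\nu$ contains each block $\fB_a$ with $\tau_a>\tau_a'$. Then
\[
\|\nu_\tau*b_{\tau'}\|+\|b_{\tau'}*\nu_\tau\|\lesssim W^22^{-c(\tau_i-\tau'_i)}.
\]
\end{lemma}
\begin{proof}
After a dilation, $\max(\tau_a,\tau_a')=0$ for all $a$. Either convolution, call it $T$, is then tame of size $O(W^2)$ and contains all blocks. Let $\phi$ be a smooth probability bump of radius $\varepsilon$. Corollary \ref{cor:real} gives $\|T-T*\phi\|\lesssim W^2\varepsilon^c$. Replacing $b_{\tau'}$ by $\mathrm r_ib_{\tau'}=0$ moves each point by $O(2^{\tau_i'})$. Hence $\|T*\phi\|_{L^1}\lesssim W^22^{\tau'_i}/\varepsilon$. Take $\varepsilon=2^{\tau_i'/2}$.
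\end{proof}

\begin{proposition}\label{prop:real}
Let $W\ge2$ and $\eta\ge1/W$. Let $(\theta^u)$ be a measurable family, indexed by a probability space, of tame measures of size $W$ that contain all blocks. Assume that
\begin{equation}\label{column}
\EE_u\|\theta^u*F\|_2^2\le\eta^2\|F\|_2^2,\qquad F\in L^2(G).
\end{equation}
Then
\begin{equation}\label{realmax}
\Big(\EE_u\big\|\sup_\tau|\theta^u_\tau*F|\big\|_2^2\Big)^{1/2}\lesssim\eta(\log W)^C\|F\|_2.
\end{equation}
If in addition $\mathrm r_1\theta^u=0$ for all $u$, then for any numbers $|c_l|\le1$,
\begin{equation}\label{realsing}
\Big(\EE_u\Big\|\sup_{l_0,l_1,\tau'}\Big|\sum_{l_0\le l<l_1}c_l\,\theta^u_{(l,\tau')}*F\Big|\Big\|_2^2\Big)^{1/2}\lesssim\eta(\log W)^C\|F\|_2.
\end{equation}
\end{proposition}

\begin{proof}
We induct on $L$. The case $L=0$ is trivial.

\smallskip\noindent\textbf{Step 1.} Let $\psi^i$ be the convolution, in a fixed order, of the uniform measures on the segments $[0,1]X_\beta$, $\beta\in\fB_i$. For $E\subseteq[L]$ let $\psi^E$ be the ordered convolution of the $\psi^i$, $i\in E$, and let $\mathrm r_E=\prod_{i\in E}\mathrm r_i$. The maximal operator of the dilates of $\psi^E$ is bounded on $L^2$ by the one-dimensional maximal theorem. Put
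\[
b^u:=\sum_{E\subseteq[L]}(-1)^{|E|}\psi^E*\mathrm r_E\theta^u.
\]
This measure is tame and contains all blocks. Pairing $E$ with $E\cup\{i\}$ shows that $\mathrm r_ib^u=0$ for every $i$.

Convolution with $\mathrm r_E\theta^u$ is a strong limit of convolutions with dilates of $\theta^u$. So $\mathrm r_E\theta^u$ satisfies \eqref{column}, and $b^u$ does too, up to a constant. For $E\ne\emptyset$, the measure $\mathrm r_E\theta^u$ lives on the subgroup generated by the remaining blocks, and the induction hypothesis applies on each coset. In \eqref{realsing} the terms with $1\in E$ vanish, and in the other terms $\psi^E_{(l,\tau')}$ does not depend on $l$. Thus it suffices to prove both estimates for $b^u$.

\smallskip\noindent\textbf{Step 2.} Define $B_\tau F:=(b^u_\tau*F)_u\in L^2(du;L^2(G))$. By Lemma \ref{lem:orth},
\begin{equation}\label{cotlar}
\|B_\tau^*B_{\tilde\tau}\|+\|B_\tau B_{\tilde\tau}^*\|\lesssim\min(\eta^2,W^22^{-c|\tau-\tilde\tau|}).
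\end{equation}
The Cotlar--Stein lemma gives $\|\sum_\tau c_\tau B_\tau\|\lesssim\eta(\log W)^L$ whenever $|c_\tau|\le1$. Random signs bound $(\sum_\tau\|B_\tau F\|^2)^{1/2}$, and \eqref{realmax} follows.

\smallskip\noindent\textbf{Step 3.} For \eqref{realsing} we may assume that only finitely many $c_l$ are non-zero. Put $F_l:=c_lb^u_{(l,\tau')}*F$, and let $H_l$ be convolution with $\psi^1_{le_1}$. Then
\[
\sum_{l<l_1}F_l=(1-H_{l_1})\sum_lF_l+\sum_{a\ge1}H_{l_1}F_{l_1-a}-\sum_{a\le0}(1-H_{l_1})F_{l_1-a}.
\]
For the first term use the maximal inequality for $H_l$, replace the supremum in $\tau'$ by a square sum, and apply Step 2 with random signs in $\tau'$.

For the other terms fix $a$, and let $B^a_{(l,\tau')}$ be $H_{l+a}B_{(l,\tau')}$ if $a\ge1$, and $(1-H_{l+a})B_{(l,\tau')}$ if $a\le0$. Its norm is $O(W^22^{-c|a|})$, by Lemma \ref{lem:orth} in the first case and by Corollary \ref{cor:real} in the second. Also $\|B^a_\tau(B^a_{\tilde\tau})^*\|\lesssim\|B_\tau B^*_{\tilde\tau}\|$. Schur's test gives
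\[
\sum_\tau\|B^a_\tau F\|^2\lesssim\sum_{\tau\in\ZZ^L}\min\big(\eta^2,W^42^{-c|a|},W^22^{-c|\tau|}\big)\|F\|_2^2.
\]
The square roots of these bounds sum over $a$ to $O(\eta(\log W)^C\|F\|_2)$.
\end{proof}

\begin{corollary}\label{cor:disc}
Let $\Lambda=\Lambda(\fB)$ act on $X$. Let $\theta^u$ be smooth densities supported in $\{|y|\le W\}$, with derivatives up to order $2D+1$ bounded by $W$, which satisfy \eqref{column} with $\eta\ge1/W$. Fix $t^0\in\NN^\fB$ and a class $b+q\Lambda$. Then \eqref{realmax}, and \eqref{realsing} with $c_l=1$ if $\mathrm r_1\theta^u=0$, hold for
\[
\Op_{t^0+\tau}(\theta^u,\one_{b+q\Lambda})f,\qquad\tau\in\NN^L,
\]
in place of $\theta^u_\tau*F$, with the bound $Cq^D\big(\eta+W^C2^{-\min t^0}\big)(\log W)^C\|f\|_2$.
\end{corollary}
\begin{proof}
By transference \cite{Cal}, which applies because $\Lambda$ is amenable, we may take $X=\Lambda$. Splitting $f$ into residue classes reduces us to $q=1$. The operator is then $(\theta^u_t*f)|_\Lambda$, where $t=t^0+\tau$ and $f$ is regarded as a measure on $G$.

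On $\RR$ we have $\delta_0=\one_{[0,1]}+((1-x)\one_{[0,1]})'$. Take tensor products and express the coordinate derivatives through invariant vector fields. This gives
\[
\delta_0=\sum_PP*\zeta_P=\sum_P\zeta_P'*P,
\]
where $P$ runs over products of at most $D$ of the derivatives $Y_i$ at the identity, and $\zeta_P,\zeta'_P$ are bounded and compactly supported. Hence
\[
\theta^u_t*f=\sum_{P,P'}2^{-\langle\gamma,t\rangle}\,\zeta'_{P'}*(P'*\theta^u*P)_t*(\zeta_P*f),
\]
where $\gamma=\gamma(P,P')\in\NN^\fB$ is non-zero unless $P=P'=\delta_0$.

The map $f\mapsto\zeta_P*f$ is bounded from $\ell^2(\Lambda)$ to $L^2(G)$. The positive map $F\mapsto(|\zeta'_{P'}|*F)|_\Lambda$ is bounded from $L^2(G)$ to $\ell^2(\Lambda)$. A fixed dilate of $P'*\theta^u*P$ is tame of size $W^C$ and contains all blocks. It is killed by $\mathrm r_1$ if $\theta^u$ is. Now apply Proposition \ref{prop:real} to each term. When $\gamma\ne0$, use $\eta=W^C$, extract the factor $2^{-\langle\gamma,t^0\rangle}$, and absorb the dependence of $2^{-\langle\gamma,\tau\rangle}$ on $l$ into $c_l$.
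\end{proof}

\section{An Ionescu--Wainger principle for positive operators}\label{s:arith}

\subsection{Product spaces}
Let $\Omega=\prod_i\Omega_i$ be a finite product of finite sets, with uniform probability $\PP$. Let $\EE_i$ average the $i$-th coordinate. The Hoeffding components of $F$ are $F_S:=\prod_{i\in S}(1-\EE_i)\prod_{i\notin S}\EE_iF$. We say that $F$ has \emph{order} at most $\kappa$ if $F_S=0$ for $|S|>\kappa$. We use two facts due to Bourgain \cite{BW}; see also \cite{Kw,RW}. The constants do not depend on $\Omega$.
\begin{itemize}
\item[(H1)] For $1<p<\infty$, the projection $F\mapsto\sum_{|S|\le\kappa}F_S$ has norm $O_{p,\kappa}(1)$ on $L^p(\Omega)$.
\item[(H2)] If $F$ has order at most $\kappa$ and $R\ge2$, then $\|F\|_R\lesssim_{R,\kappa}\|(\sum_S|F_S|^2)^{1/2}\|_R$.
\end{itemize}
(To see (H2), symmetrize each coordinate against an independent copy and apply Bonami's inequality.)

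In the next lemma a \emph{cylinder} is a set $\cC\subseteq\Omega$ obtained by fixing at most $\kappa$ coordinates. A subscript $\cC$ on a measure denotes conditioning on $\cC$.

\begin{lemma}\label{lem:global}
Let $R$ be an even integer and $R'$ the dual exponent. Let $\sigma$ be a probability measure on $\Omega$ such that
\begin{equation}\label{pseudo}
\tfrac12\PP(\cC)\le\sigma(\cC)\le2\PP(\cC),\qquad\|F\|_{L^R(\sigma_\cC)}\le2\|F\|_{L^R(\PP_\cC)}
\end{equation}
for all cylinders $\cC$ and all $F$ of order at most $\kappa$. Then for every $U$ of order at most $\kappa$ and every function $\rho$,
\[
\int|U\rho|\,d\sigma\lesssim_{R,\kappa}\|U\|_{L^{R'}(\PP)}\max_\cC\|\rho\|_{L^{R'}(\sigma_\cC)}.
\]
\end{lemma}
\begin{proof}
Changing the phase of $\rho$, we may assume that $U\rho\ge0$. Let $\nu$ be the density of $\rho\,d\sigma$ with respect to $\PP$. For a cylinder $\cC$ that fixes the coordinates in $T$, let $\nu^\cC$ be the restriction of $\nu$ to $\cC$, regarded as a function of the other coordinates. Put
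\[
P_\cC:=\sum_{|S|\le\kappa-|T|}(\nu^\cC)_S,\qquad Y_\cC:=\sum_{|S|\le\kappa-|T|}|(\nu^\cC)_S|^2,\qquad\Gamma:=\max_\cC\|P_\cC\|_2.
\]

Fix a set $S_1$ of free coordinates and their values $\omega_{S_1}$. As functions of the remaining coordinates, the terms $(\nu^\cC)_S$ of $P_\cC$ with $S\supseteq S_1$ are orthogonal. Their sum is obtained by applying $\prod_{i\in S_1}(1-\EE_i)$ to $\omega_{S_1}\mapsto P_{\cC\cap\{\omega_{S_1}\}}$, so its $L^2$ norm is at most $2^\kappa\Gamma$. For any set $T'$ of free coordinates, group the sets $S$ according to $S_1=S\cap T'$. This gives
\[
\EE(Y_\cC\mid\omega_{T'})\le2^{|T'|}4^\kappa\Gamma^2.
\]
The power $Y_\cC^a$ is a sum of non-negative functions, each of at most $a\kappa$ coordinates. Hence $\EE Y_\cC^{a+1}\lesssim_{a,\kappa}\Gamma^2\EE Y_\cC^a$, and (H2) yields $\|P_\cC\|_R\lesssim\Gamma$.

On the other hand, by H\"older's inequality and \eqref{pseudo},
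\[
\|P_\cC\|_2^2=\frac{\sigma(\cC)}{\PP(\cC)}\int\overline{P_\cC}\,\rho\,d\sigma_\cC\lesssim\Gamma\|\rho\|_{L^{R'}(\sigma_\cC)}.
\]
Therefore $\Gamma\lesssim\max_\cC\|\rho\|_{L^{R'}(\sigma_\cC)}$. Finally, $\int U\rho\,d\sigma=\EE(UP_\Omega)\lesssim\|U\|_{R'}\Gamma$.
\end{proof}

\subsection{Arithmetic weights}
Fix an integer $\kappa$ and let $n$ be large. Let $\mathcal P$ be the set of primes in $(\sqrt n,n^\kappa]$. With $\fp$ running over primes, put
\[
Q_0:=\prod_{\fp\le\sqrt n}\fp^{\lceil\kappa\log_2n\rceil},\qquad Q:=Q_0\prod_{\fp\in\mathcal P}\fp^\kappa.
\]
Let $\cQ^*$ consist of the divisors of the numbers $Q_0\prod_{\fp\in S}\fp^\kappa$ with $S\subseteq\mathcal P$ and $|S|\le\kappa$. This set contains every $q\le n^{\kappa/2}$, its elements are $2^{o(n)}$, and $\log Q\le n^{O(1)}$.

A function on $\widehat\ZZ^r$ has \emph{level in $\cQ^*$} if it is a sum of $q$-periodic functions with $q\in\cQ^*$. Each class modulo $Q_0$ in $(\ZZ/Q\ZZ)^r$ is a copy of
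\[
\Omega:=\prod_{\fp\in\mathcal P}(\ZZ/\fp^\kappa\ZZ)^r.
\]
A $Q$-periodic function has level in $\cQ^*$ exactly when it has order at most $\kappa$ on each class.

Choose $z$ uniformly from the points of one class that lie in a box with sides at least $2^{cn}$. The law of any bounded number of coordinates of $z$ in $\Omega$ is uniform up to a relative error $O(2^{-cn/2})$. If $F$ has bounded order and $R$ is even, then $|F|^R$ has $n^{O(1)}$ Hoeffding components, each of $L^1$ norm $O(\|F\|_R^R)$. The same is true after conditioning on a cylinder. So for large $n$ the law of $z$ satisfies \eqref{pseudo}, with any fixed order in place of $\kappa$. So does every convex combination of such laws.

\begin{proposition}\label{prop:IW}
For $z\in\ZZ^r$ let $\sS(z)$ be composition with an invertible measure-preserving transformation of $X$. Let $J\subset\RR^r$ be a dyadic box. Assume that for every $1<p<\infty$,
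\begin{equation}\label{hyp}
\big\|\sup_j\EE_{z\in2^jJ,\ z\equiv a\,(q)}\sS(z)|f|\big\|_p\le C_p\,n\|f\|_p
\end{equation}
for all $a$ and $q$, where the supremum is over those $j$ for which all sides are at least $q$. Assume also that the same holds when any subset of the variables is given fixed values. Then for $1<p\le2$ and every function $U$ on $\widehat\ZZ^r\times X$ with level in $\cQ^*$,
\[
\big\|\sup_j\EE_{z\in2^jJ}\sS(z)|U(z,\cdot)|\big\|_p\lesssim n^2\|U\|_{L^p(\widehat\ZZ^r\times X)},
\]
where the supremum is over those $j$ for which all sides are at least $2^{cn}$. The implied constant depends only on $p,r,\kappa,c$ and the constants in \eqref{hyp}.
\end{proposition}

The point is that the exponent of $n$ does not depend on $\kappa$.

\begin{proof}
\textbf{Step 1.} By the triangle inequality we may restrict $z$ to one class modulo $Q_0$. We may also restrict $j$ to a finite set. For $V$ on $\Omega\times X$, let $\mathcal SV:=\sup_j\EE_z\sS(z)|V(z,\cdot)|$ be the resulting maximal function.

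It suffices to treat $p=R'$ for all large even $R$, provided we allow functions of order at most $2\kappa$. Indeed, this case applied to $|U|^2$, together with the Cauchy--Schwarz inequality, gives the estimate for $p=2R'$. By (H1) we can then interpolate. Accordingly, cylinders will now fix at most $2\kappa$ coordinates. Below, $C_0$ denotes constants independent of $R$.

\smallskip\noindent\textbf{Step 2.} Given $j$, call a variable \emph{long} if its side is at least $Q$, and \emph{short} otherwise. Let $\sigma^j$ be the law on $\Omega$ under which the short variables have their actual distribution, while the long ones are uniform and independent of them. A short side takes at most $\log_2Q+1$ values. So there are $O(n^{C_0})$ distinct pairs consisting of the set of short variables and their scales. Let $\sigma$ be the mean of the corresponding laws. It satisfies \eqref{pseudo}.

Fix such a pair. Freeze the short variables, and split the long ones into classes modulo $Q$. Each class has at most $2^r$ times its uniform probability, and $V$ is constant on it. By \eqref{hyp}, the supremum over the long scales has norm $\lesssim n\int\|V(\omega,\cdot)\|_p\,d\sigma^j(\omega)$. Summing over the pairs gives the first of the estimates
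\begin{equation}\label{twoest}
\|\mathcal SV\|_p\lesssim n^{C_0}\|V\|_{L^p(\sigma\times\mu)},\qquad\|\mathcal S(\one_\cC\otimes f)\|_p\lesssim n\,\sigma(\cC)\|f\|_p.
\end{equation}
The second follows directly from \eqref{hyp}, since a cylinder is a residue class to a modulus $2^{o(n)}$.

\smallskip\noindent\textbf{Step 3.} Choose disjointly supported $\phi_j\ge0$ with $\|\sum_j\phi_j\|_R\le1$ such that
\[
\|\mathcal SU\|_p=\sum_j\int\phi_j\,\EE_z\sS(z)|U(z,\cdot)|\,d\mu.
\]
By \eqref{twoest}, the positive functional $V\mapsto\sum_j\int\phi_j\EE_z\sS(z)V(z,\cdot)\,d\mu$ has a density $\rho$ with respect to $\sigma\times\mu$, and
\[
\|\rho\|_{L^R(\sigma\times\mu)}\lesssim n^{C_0},\qquad\big\|\|\rho\|_{L^1(\sigma_\cC)}\big\|_{L^R(X)}\lesssim n.
\]
There are $O(n^{C_0})$ cylinders, and $\sigma(\cC)\gtrsim n^{-C_0}$. Hence
\[
\big\|\max_\cC\|\rho\|_{L^1(\sigma_\cC)}\big\|_{L^R(X)}\lesssim n^{1+C_0/R},\qquad\big\|\max_\cC\|\rho\|_{L^2(\sigma_\cC)}\big\|_{L^R(X)}\lesssim n^{2C_0}.
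\]
Apply Lemma \ref{lem:global} at each point of $X$, and use $\|\rho\|_{R'}\le\|\rho\|_1^{1-2/R}\|\rho\|_2^{2/R}$ and H\"older's inequality. We obtain
\[
\|\mathcal SU\|_p=\iint|U|\rho\,d\sigma\,d\mu\lesssim n^{1+5C_0/R}\|U\|_{L^p(\PP\times\mu)}.
\]
This suffices when $R\ge5C_0$.
\end{proof}

\subsection{Arithmetic projections}
Let $\Lambda\cong\ZZ^D$ be admissible, and let $\cQ\subseteq\cQ^*$ be closed under taking divisors. Let $v_\cQ$ be the sum of the additive characters of $\Lambda$ whose order lies in $\cQ$. By M\"obius inversion,
\begin{equation}\label{mobius}
v_\cQ=\sum_{q\in\cQ}c_q\,q^D\one_{q\Lambda},\qquad|c_q|\le\#\cQ.
\end{equation}
In particular $v_\cQ(x\cdot y)=v_\cQ(y\cdot x)=v_\cQ(x+y)$. Also
\begin{equation}\label{reproduce}
\EE_{y\in\widehat\Lambda}v_\cQ(y)F(y)=F(0)\quad\text{if $F$ is $q$-periodic for some $q\in\cQ$.}
\end{equation}

\begin{lemma}\label{lem:lift}
Let $\Lambda$ act on $X$, and let $\BB\subset\Lambda$ be a box with sides at least $2^{cn}$. Define the \emph{lift} of $f$ by
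\[
\tilde f(b):=\EE_{y\in\BB}v_\cQ(b\cdot y)\pi(y)f,\qquad b\in\widehat\Lambda.
\]
Then $\|\tilde f\|_{L^p(\widehat\Lambda\times X)}\lesssim\|f\|_p$ for $p=2$. If $\cQ=\cQ^*$, this holds for all $1<p\le2$.
\end{lemma}
\begin{proof}
Work at a fixed point of $X$, and give $\BB$ normalized counting measure. Up to a reflection, the adjoint map is $F\mapsto(v_\cQ*F)|_\BB$. For even $R$, \eqref{pseudo} gives $\|v_\cQ*F\|_{L^R(\BB)}\lesssim\|v_\cQ*F\|_{L^R(\widehat\Lambda)}$. Convolution with $v_\cQ$ is an orthogonal projection. If $\cQ=\cQ^*$, it is bounded on $L^R$ by (H1). The lemma follows by duality and interpolation.
\end{proof}

\section{Multi-parameter nilpotent circle method: Proof of Theorem \ref{thm:model}}\label{s:circle}

Theorem \ref{thm:model} is trivial for $k=0$. We fix $k\ge1$ and assume it for fewer than $k$ variables.

\subsection{Preliminaries}
Fix a degree bound $d_0$. A \emph{configuration} in $r\le k$ variables $m=(m',m_r)$ consists of two objects:
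\begin{itemize}
\item an action $\pi$ on $X$ of $\Lambda=\Lambda(\fB)$, where $\fB:=\{\alpha\in\{0,\dots,d_0\}^r:\alpha_r\ge1\}$;
\item operators $\sS(m')=\pi_0(g_0(m'))$, where $g_0$ is a polynomial map of degree at most $d_0$ into some admissible lattice acting on $X$ through $\pi_0$.
\end{itemize}
We put $h(m):=\sum_{\alpha\in\fB}m^\alpha X_\alpha$ and use the notation \eqref{tj}. All estimates will be uniform in the configuration.

Let $B\ge2k+2$. We will choose integers $B\ll K_1\ll K_2\ll K_3$, in this order, and we set $\kappa=4K_1$ in Section \ref{s:arith}. Implied constants, and exponents written $O(1)$, may depend on all of these. An exponent written $C(K_i)$ does not depend on the later parameters.

The \emph{level} $n$ is a sufficiently large integer, and $n_0:=\lfloor n/4\rfloor$. Let $I=I'\times I_r\subseteq[0,1)^r$ be a dyadic box with $|I|\ge n^{-B}$. For a family of functions $f_j(m')$ on $X$ define
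\[
\mx{f_j(m')}_p:=\big\|\sup_{\min j\ge n}\EE_{m'\in2^{j'}I'}\sS(m')|f_j(m')|\big\|_p,\qquad j=(j',j_r).
\]
By $(\mathrm a_{r-1})$, a family that is dominated by a single function $f^*$ satisfies
\begin{equation}\label{outer}
\mx{f_j(m')}_p\lesssim n\|f^*\|_p.
\end{equation}
This remains true if $I'$ is replaced by any dyadic box of volume at least $n^{-O(1)}$.

Let $\varphi_n$ be a fixed smooth probability density on $G(\fB)$, rescaled to have support in $\{|y|\le n^{-K_2}\}$. Let $v_n:=v_{[n^{K_1}]}$. Let $\fm_u$ be the law of $h(u,u_r)$, where $u_r$ is uniform in $I_r$. Let $\lambda_a$ be the law of $h(a,a_r)$ on $\widehat\Lambda$, where $a_r$ is uniform in $\widehat\ZZ$. Whenever $u$ and $m'$ occur together, $u=(2^{-j_i}m_i)_{i<r}$. Define
\[
F_j(m'):=\EE_{m_r\in2^{j_r}I_r}\pi(h(m)),\qquad\Pi_t:=\Op_t(\varphi_n,v_n),\qquad L^n_j(m'):=\Op_{t(j)}(\fm_u*\varphi_n,\lambda_{m'}*v_n).
\]
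The operator $\Pi_t$ plays the role of the projection onto the major arcs, and $L^n_j$ is our approximation to $F_j$. Let $L_j^{n,*}$ be defined like $L^n_j$, with $v_{\cQ^*}$ in place of $v_n$.

A family of densities $\theta^u(y)$ is \emph{regular} if it is supported in $\{|y|\lesssim1\}$, if $\|\theta^u\|_1\lesssim1$, and if its derivatives in $(u,y)$ of each fixed order are $n^{O(1)}$. An example is $\fm_u*\varphi_n$.

We write $\approx$ between two operators at scale $t$ if their kernels differ by $O(2^{-cn})(\one_{|y|\lesssim1})_t$. By \eqref{crude} and \eqref{outer}, such a difference contributes $O(2^{-cn}\|f\|_p)$ to $\mx{\cdot}_p$. These relations come from Riemann sums. If $\Theta$ is Lipschitz and $w$ is $q$-periodic, then
\begin{equation}\label{riemann}
\EE_{z\in2^jJ}\Theta(2^{-j}z)w(z)=\frac1{|J|}\int_J\Theta\ \cdot\ \EE w+O\Big(\frac{q\|w\|_\infty(\|\Theta\|_\infty+\operatorname{Lip}\Theta)}{\min_i2^{j_i}|J_i|}\Big)
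\end{equation}
for any bounded box $J$. We apply this after expanding by \eqref{mobius}. The periods, the norms and the number of terms are then $2^{o(n)}$, while the sides are at least $2^{cn}$. For instance, if $\min j\ge n$, then
\begin{gather}
F_j(m')\Pi_{t(j)}\approx L^n_j(m'),\label{approx1}\\
\Op_{t(j)}(\theta^u,\lambda_{m'}*v_\cQ)\,\Pi_{t(n_0,\dots,n_0)}\approx\Op_{t(j)}(\theta^u,\lambda_{m'}*v_n).\label{approx2}
\end{gather}
In \eqref{approx2}, $\theta$ is regular and $[n^{K_1}]\subseteq\cQ\subseteq\cQ^*$. We used that $v_\cQ*v_n=v_n$, and that $\theta^u_{t(j)}$ is almost invariant under translations at the smaller scale.

Let $\tilde f$ be the lift for a box $\BB$ with $2^{-t}\circ\BB\subseteq\{|y|\le2^{-cn}\}$. The same almost invariance gives
\begin{equation}\label{approx3}
\Op_t(\theta^u,\lambda*v_\cQ)f\approx\sum_y\theta^u_t(y)\,\pi(y)\big[(\lambda*\tilde f)(y)\big]
\end{equation}
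for every probability measure $\lambda$ on $\widehat\Lambda$. Indeed, the kernel on the right is $(\lambda*v_\cQ)(x)\,\EE_{y\in\BB}\theta^u_t(x\cdot y^{-1})$.

\subsection{Minor arc estimates}

\begin{lemma}\label{lem:minor}
Suppose that $K_1$ is large in terms of $B$, and $K_2$ in terms of $K_1$. If $\min j\ge n_0$, then $\|\Pi_{t(j)}\|_{2\to2}\lesssim1$ and
\[
\big(\EE_{m'\in2^{j'}I'}\|F_j(m')(1-\Pi_{t(j)})f\|_2^2\big)^{1/2}\lesssim n^{-B-4}\|f\|_2.
\]
\end{lemma}
\begin{proof}
Write $t=t(j)$. Use \eqref{approx3} with $\lambda=\delta_0$ and a cube of side $2^{\lfloor n/8\rfloor}$. Up to a negligible error,
\[
\|\Pi_tf\|_2^2\lesssim\sum_y(\varphi_n)_t(y)\|\tilde f(y)\|_2^2.
\]
By \eqref{riemann} and Lemma \ref{lem:lift}, the right side is $O(\|f\|_2^2)$.

Let $T:=\EE_{m'}F_j(m')^*F_j(m')$. It remains to show that $\|T(1-\Pi_t)\|\lesssim n^{-2B-8}$. The operator $T$ is an average over a box along the polynomial map $h(m',\tilde m_r)^{-1}\cdot h(m',m_r)$. This map is the image of the canonical map into some $\Lambda(\fA)$. Its coefficient of $m^\alpha$ is $X_\alpha$, so the homomorphism $\Lambda(\fA)\to\Lambda$ has a section that respects the dilations. Apply Theorem \ref{thm:weyl} with $\delta=n^{-4B-8}$. Up to a scalar factor at most $n^{2B}$, the operator $T$ is within $\delta$ of a sum of $\delta^{-C}$ operators $R$ that satisfy \eqref{flat} on $\Lambda$. Choose $K_1$ so that $q_R\le n^{K_1}$ for all $R$.

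Let $y$ lie in the support of $(\varphi_n)_t$, and let $b\in[0,q_R)^D$ represent its class modulo $q_R$. Then $\|R\pi(y)-R\pi(b)\|\lesssim\delta^{-C}n^{-K_2}$. By \eqref{riemann} and \eqref{reproduce}, the kernel of $\Pi_t$ has mass $\one_{b=0}+O(2^{-cn})$ on the class of $b$. Hence $\|R(1-\Pi_t)\|\lesssim n^{C(K_1)-K_2}$, and the lemma follows.
\end{proof}

There is also a continuous version. The measure $\int\fm_u^**\fm_u\,du$, where $\fm_u^*$ is the reflection of $\fm_u$, satisfies the hypotheses of Corollary \ref{cor:real} with $W=n^{2B}$. So for every unitary representation $\Sigma$ of $G(\fB)$, and every probability measure $\nu$ supported in $\{|y|\le n^{-K_2}\}$,
\begin{equation}\label{realminor}
\int_{[0,1]^{r-1}}\|\Sigma(\fm_u*\nu-\fm_u)F\|^2\,du\lesssim n^{2B-cK_2}\|F\|^2.
\end{equation}

\subsection{Major arc estimates}

\begin{lemma}\label{lem:major}
Let $\theta$ be regular. Then
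\begin{equation}\label{majp}
\mx{\Op_{t(j)}(\theta^u,\lambda_{m'}*v_{\cQ^*})f}_p\lesssim n^2\|f\|_p,\qquad1<p\le2.
\end{equation}
Put $F^0(m'):=\EE_{0\le m_r<2^{n_0}}\pi(h(m))$. If $\cQ\subseteq\cQ^*$ is closed under taking divisors, then
\begin{equation}\label{maj2}
\mx{\Op_{t(j)}(\theta^u,\lambda_{m'}*v_\cQ)f}_2\lesssim n^2\big(\EE_{m'\in[0,2^{n_0})^{r-1}}\|F^0(m')f\|_2^2\big)^{1/2}+2^{-cn}\|f\|_2.
\end{equation}
\end{lemma}
\begin{proof}
Let $\tilde f$ be the lift for $\BB=\Lambda\cap(2^{t(2n_0,\dots,2n_0)}\circ[0,1)^D)$, and put $U(a,b):=(\lambda_a*\tilde f)(b)$. By \eqref{mobius}, $U$ has level in $\cQ^*$ as a function of $(a,b)$ jointly. This stays true in Malcev coordinates. By \eqref{approx3} we have to estimate
\[
\sup_j\EE_{m'\in2^{j'}I'}\sum_y|\theta^u_{t(j)}(y)|\,\sS(m')\pi(y)|U(m',y)|.
\]

Write $y$ in Malcev coordinates $z$. Partition the $(u,z)$-space into dyadic cubes of side $n^{-O(1)}$, so small that $\theta$ varies by at most $1$ on each. Replace $|\theta|$ by its supremum on each cube. Since $\|\theta^u\|_1\lesssim1$, the expression is dominated by a combination, with total weight $O(1)$, of the maximal functions in Proposition \ref{prop:IW} for these cubes. The operators are $\sS(m')\pi(z_1Y_1)\cdots\pi(z_DY_D)$. They satisfy \eqref{hyp}, by composing the induction hypothesis with $D$ applications of \eqref{shift} and using Remark \ref{rem:prog}. Thus in both cases the left side is $\lesssim n^2\|U\|_p+2^{-cn}\|f\|_p$.

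Since $\|U\|_p\le\|\tilde f\|_p$, Lemma \ref{lem:lift} gives \eqref{majp}.

We turn to \eqref{maj2}. By \eqref{riemann}, the mean over $a\in\widehat\ZZ^{r-1}$ in $\|U\|_2^2$ may be replaced by the mean over $m'\in[0,2^{n_0})^{r-1}$. For $m\in[0,2^{n_0})^r$, right translation by $h(m)$ changes only a proportion $O(2^{-n_0})$ of $\BB$. As $v_\cQ$ is a class function, the lift of $\pi(h(m))f$ at $b$ is $\tilde f(h(m)^{-1}\cdot b)$, up to $O(2^{-cn}\|f\|_2)$ in $L^2(X)$. Averaging in $m_r$, we see that $U(m',\cdot)$ is the lift of $F^0(m')f$, up to an error of the same kind. Now apply Lemma \ref{lem:lift}.
\end{proof}

\begin{lemma}\label{lem:err}
Let $\theta$ be regular, and suppose that \eqref{column} holds with $u$ uniform in $[0,1]^{r-1}$ and $\eta\ge n^{-O(1)}$. Then
\[
\mx{\Op_{t(j)}(\theta^u,\lambda_{m'}*v_n)f}_2\lesssim n^{C(K_1)}\eta\|f\|_2.
\]
\end{lemma}
\begin{proof}
The function $\lambda_{m'}*v_n$ is a combination of the indicators $\one_{b+q\Lambda}$, $q\le n^{K_1}$, with coefficients at most $n^{C(K_1)}$. Partition $I'$ into sufficiently small dyadic cubes of side $n^{-O(1)}$. If $u$ and $\bar u$ lie in the same cube, then by \eqref{crude}
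\[
|\Op_{t(j)}(\theta^u,\lambda_{m'}*v_n)f|\lesssim\eta\cM f+n^{C(K_1)}\sum_{q,b}\sup_{\min t\ge n}|\Op_t(\theta^{\bar u},\one_{b+q\Lambda})f|.
\]
The right side does not depend on $j$ or $m'$. Apply \eqref{outer} on each cube and average over $\bar u$ in that cube. Then average over the cubes and apply Corollary \ref{cor:disc}, with one generator in each block.
\end{proof}

\subsection{Changing the level}

\begin{proposition}\label{prop:level}
We have $\mx{(L_j^{n+1}-L_j^n)f}_2+\mx{(L_j^{n,*}-L^n_j)f}_2\lesssim n^{-B-2}\|f\|_2$.
\end{proposition}
\begin{proof}
Let $\cQ$ be $[(n+1)^{K_1}]$ or $\cQ^*$, and let $\theta$ be regular. By \eqref{approx2},
\[
\Op_{t(j)}(\theta^u,\lambda_{m'}*(v_\cQ-v_n))\approx\Op_{t(j)}(\theta^u,\lambda_{m'}*v_\cQ)(1-\Pi_{t(n_0,\dots,n_0)}).
\]
The last factor does not depend on $j$ or $m'$. So \eqref{maj2} and Lemma \ref{lem:minor}, for the box $[0,1)^r$, bound this term by $n^{-B-2}\|f\|_2$. What remains is $\Op_{t(j)}(\fm_u*(\varphi_{n+1}-\varphi_n),\lambda_{m'}*v_n)$. By \eqref{realminor} and Lemma \ref{lem:err} it contributes $n^{C(K_1)-cK_2}\|f\|_2$, which suffices when $K_2$ is large.
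\end{proof}

\subsection{Transition estimates}
Let $r\ge2$. Write $\fB=\{0,\dots,d_0\}\times\fB'$, and let $X'_\beta$ be the generators of $\Lambda'=\Lambda(\fB')$. For real $x$ define a homomorphism $\iota_x:G(\fB')\to G(\fB)$ by
\[
\iota_xX'_\beta:=\sum_{a=0}^{d_0}x^aX_{(a,\beta)}.
\]
\emph{Freezing} $m_1$ produces the configuration $(\pi\circ\iota_{m_1},\sS(m_1,\cdot))$ in $r-1$ variables, with the box $I_2\times\dots\times I_r$. It has the same operators $F_j(m')$. We mark its other objects with a prime. In particular $L_j'(m')$ is its approximation at level $n$.

\begin{proposition}\label{prop:trans}
We have $\mx{\one_{j_1=n}(L'_j-L^n_j)f}_2\lesssim n^{-B-2}\|f\|_2$.
\end{proposition}
\begin{proof}
Let $j_1=n$ throughout. For $\tau\in\NN^{\fB'}$ define $t[\tau]\in\NN^\fB$ by $t[\tau]_{(a,\beta)}:=an+\tau_\beta$. Then
\begin{equation}\label{intertwine}
\iota_{m_1}(2^\tau\circ y)=2^{t[\tau]}\circ\iota_{u_1}y,\qquad u_1=2^{-n}m_1.
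\end{equation}
From now on let $\tau_\beta:=\langle\beta,(j_2,\dots,j_r)\rangle$ and $\tau^0_\beta:=|\beta|n_0$. Thus $t[\tau]=t(j)$ and $t[\tau^0]=t(n,n_0,\dots,n_0)$. Put $l_*:=\lceil K_3\log_2n\rceil$ and
\[
\Pi^0:=\Pi_{t[\tau^0]},\qquad\Pi_j^\flat:=\Pi_{t[\tau-2l_*]},
\]
where $2l_*$ is subtracted from every coordinate. We estimate separately the three terms of
\[
L_j'-L^n_j=L_j'(1-\Pi^0)+L_j'(\Pi^0-\Pi_j^\flat)+(L_j'\Pi_j^\flat-L^n_j).
\]
For the first two we use Minkowski's inequality to take the mean over $m_1\in2^nI_1$ outside the norm.

\smallskip\noindent\textbf{Step 1.} For each $m_1$, apply \eqref{maj2} in the frozen configuration to the function $(1-\Pi^0)f$. Average over $m_1$, and apply Lemma \ref{lem:minor} in the original configuration, with the scale $(n,n_0,\dots,n_0)$ and the box $I_1\times[0,1)^{r-1}$. The first term contributes $O(n^{-B-2}\|f\|_2)$.

\smallskip\noindent\textbf{Step 2.} For the second term, use the blocks $\{0,\dots,d_0\}\times\{\beta\}$, $\beta\in\fB'$. Change $\tau^0$ into $\tau-2l_*$ one coordinate at a time. This writes $\Pi^0-\Pi_j^\flat$ as a sum over $\beta\in\fB'$ of the operators
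\[
\sum_{\tau^0_\beta\le l<\tau_\beta-2l_*}\Delta_l,\qquad\Delta_l:=\Op_{t[\tau^{(l)}]}(\phi,v_n),\qquad\phi:=\varphi_n-(\varphi_n)_{e_\beta}.
\]
Here $\tau^{(l)}_\beta=l$. The other coordinates of $\tau^{(l)}$ are taken from $\tau^0$ or from $\tau-2l_*$ and do not depend on $l$. Note that $\mathrm r_\beta\phi=0$.

By \eqref{mobius}, $L_j'=\sum_{q\le n^{K_1}}L'_{j,q}$. The kernel of $L'_{j,q}$ on $\Lambda'$ is a $q$-periodic function times a Lipschitz function at scale $\tau$, with bounds $n^{C(K_2)}$. Fix $\beta$ and $q$, and put
\[
P_l:=\EE_{0\le z<2^{l+l_*}/q}\ \pi(qz\,\iota_{m_1}X'_\beta).
\]
Translation by $qzX_\beta'$ preserves the periodic factor. So \eqref{crude} gives
\[
|L'_{j,q}(1-P_l)\Delta_lf|\lesssim n^{C(K_2)}2^{l+l_*-\tau_\beta}\cM'\cM f.
\]
Summing this geometric series, and using \eqref{crude} once more, we get
\begin{equation}\label{cone}
\Big|L'_{j,q}\sum_l\Delta_lf\Big|\lesssim n^{C(K_2)}\cM'\Big(2^{-l_*}\cM f+\sup_j\Big|\sum_lP_l\Delta_lf\Big|\Big).
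\end{equation}
The right side depends on $m_1$, but not on $j$ or on $m_2,\dots,m_{r-1}$.

\smallskip\noindent\textbf{Step 3.} We show that the supremum in \eqref{cone} is small on average over $m_1$. Let $\nu_{u_1}$ be the law of $2^{l_*}x\,\iota_{u_1}X_\beta'$, where $x$ is uniform in $[0,1]$, and put $\vartheta^{u_1}:=\nu_{u_1}*\phi$. By \eqref{intertwine}, \eqref{riemann} and \eqref{crude},
\[
P_l\Delta_lf=\Op_{t[\tau^{(l)}]}(\vartheta^{u_1},w)f+O(n^{O(1)}2^{-l}\cM f).
\]
The errors sum to $O(2^{-cn}\cM f)$, since $l\ge n_0$. The function $w$ is an average of translates of $v_n$, and it does not depend on $l$ or $j$. So it is a combination of the indicators $\one_{b+q'\Lambda}$, $q'\le n^{K_1}$, with coefficients at most $n^{C(K_1)}$.

Clearly $\mathrm r_\beta\vartheta^{u_1}=0$. The measure $\int_0^1\nu_{u_1}^**\nu_{u_1}\,du_1$ is the dilate by $l_*e_\beta$ of the image of Lebesgue measure on $[0,1]^3$ under
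\[
(u_1,x,x')\mapsto(x-x')\sum_au_1^aX_{(a,\beta)}.
\]
This image is tame and contains the block of $\beta$. The measure $\phi$ is tame of size $n^{C(K_2)}$ and contains all blocks. Lemma \ref{lem:orth} therefore gives
\[
\int_0^1\|\vartheta^{u_1}*F\|_2^2\,du_1\lesssim n^{C(K_2)}2^{-cl_*}\|F\|_2^2.
\]
The map $u_1\mapsto\vartheta^{u_1}\in L^1$ is Lipschitz with constant $n^{O(1)}$, and $|I_1|\ge n^{-B}$. So a bound of the same form holds for the mean over $u_1=2^{-n}m_1$, $m_1\in2^nI_1$.

Now apply Corollary \ref{cor:disc} in the form \eqref{realsing}, with $t^0=t[\tau^0]$ and $W=n^{O(1)}$. Its loss in $W$ is logarithmic, so
\[
\EE_{m_1}\Big\|\sup_j\Big|\sum_lP_l\Delta_lf\Big|\Big\|_2\lesssim n^{C(K_2)-cK_3}\|f\|_2.
\]
By \eqref{cone} and \eqref{outer}, the second term contributes $O(n^{C(K_2)-cK_3}\|f\|_2)$. This suffices when $K_3$ is large.

\smallskip\noindent\textbf{Step 4.} We have $\Pi_j^\flat=\Op_{t(j)}(\varphi^\flat,v_n)$, where $\varphi^\flat$ is a regular probability density supported in $\{|y|\le n^{-K_2}\}$. The images of $\fm'$ under $\iota_{u_1}$ and of $\lambda'$ under $\iota_{m_1}$ are $\fm_u$ and $\lambda_{m'}$. By \eqref{mobius} and \eqref{reproduce},
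\[
\EE_{y\in\widehat{\Lambda'}}\,v_n'(y)\,v_n\big((\iota_{m_1}y)^{-1}\cdot b\big)=v_n(b).
\]
Hence \eqref{intertwine} and \eqref{riemann}, applied to the sum over $\Lambda'$, give
\[
L_j'\Pi_j^\flat-L^n_j\approx\Op_{t(j)}(\theta^u,\lambda_{m'}*v_n),
\]
where
\[
\theta^u=\iota_{u_1}(\fm'*\varphi_n'-\fm')*\varphi^\flat+\fm_u*(\varphi^\flat-\varphi_n).
\]
This family is regular. Apply \eqref{realminor} to the first summand for each fixed $u_1$, letting $G(\fB')$ act on $L^2(G(\fB))$ through $\iota_{u_1}$. Apply it directly to the second summand. We obtain \eqref{column} with $\eta\simeq n^{B-cK_2}$. By Lemma \ref{lem:err}, the third term contributes $O(n^{C(K_1)-cK_2}\|f\|_2)$. This exponent does not depend on $K_3$, so it suffices that $K_2$ be large.
\end{proof}

\subsection{Conclusion: proof of Theorem \ref{thm:model}}
Write $g(m)=g(m',0)\cdot h_0(m)$. Then $h_0$ is a polynomial map of degree at most $d_0:=s\deg g+1$ that vanishes when $m_k=0$. It is therefore the image of $h$ under a homomorphism defined on $\Lambda(\fB)$. With $\sS(m')=\pi(g(m',0))$ we obtain a configuration in $k$ variables, and
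\[
\mathcal A_jf:=\EE_{m\in2^jI}\pi(g(m))f=\EE_{m'\in2^{j'}I'}\sS(m')F_j(m')f.
\]
Let $\mathcal A_j^n$ and $\mathcal A_j^{n,*}$ be obtained by replacing $F_j$ with $L^n_j$ and $L_j^{n,*}$.

\begin{proposition}\label{prop:approx}
If $n$ is sufficiently large and $|I|\ge n^{-B}$, then
\[
\big\|\sup_{n\le j_1\le\dots\le j_k}\big(|\mathcal A_jf-\mathcal A_j^nf|+|\mathcal A_jf-\mathcal A_j^{n,*}f|\big)\big\|_2\lesssim n^{k-B}\|f\|_2.
\]
\end{proposition}
\begin{proof}
By Proposition \ref{prop:level} it suffices to treat $\mathcal A_j^n$. Let $L_j^{l,i}(m')$ be the approximation at level $l$ in the configuration obtained by freezing $m_1,\dots,m_i$. With $j_0:=n$, we have
\[
F_j-L_j^{n,0}=\big(F_j-L_j^{j_k,k-1}\big)+\sum_{i=1}^{k-1}\big(L_j^{j_i,i}-L_j^{j_i,i-1}\big)+\sum_{i=0}^{k-1}\ \sum_{j_i\le l<j_{i+1}}\big(L_j^{l+1,i}-L_j^{l,i}\big).
\]
Each term has a level $l\ge n$, equal to $j_k$ in the first term and to $j_i$ in the first sum. We regard the three kinds of terms in the configurations with $k-1$, $i-1$ and $i$ frozen variables, respectively. The frozen scales are then at most $l$, and the others are at least $l$.

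For fixed $l$, sum over the at most $(l+1)^k$ choices of the frozen scales, and take the means over the frozen variables outside the norm. Each resulting norm is $O(l^{-B-2}\|f\|_2)$. For the first term this follows from Lemma \ref{lem:minor} and \eqref{approx1} with $r=1$. For the two sums it follows from Propositions \ref{prop:trans} and \ref{prop:level}. Finally, sum over $l\ge n$.
\end{proof}

After a permutation of the variables, the proposition applies to each of the $k!$ orderings of $j_1,\dots,j_k$.

\begin{proof}[Proof of $(\mathrm a_k)$]
Fix $1<p_0<2$, and let $n$ be large with $|I|\ge n^{-B}$. If $j_i<n$, we fix $j_i$, freeze $m_i$ and use $(\mathrm a_{k-1})$. So the supremum over $\min j<n$ has norm $O(n^2)$ on $L^{p_0}$. By \eqref{majp}, the same is true of $\sup_{\min j\ge n}|\mathcal A^{n,*}_jf|$. Together with Proposition \ref{prop:approx} this gives, for measurable $E$ and $0<\lambda<1$,
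\[
\mu\big\{\sup_j\mathcal A_j\one_E>\lambda\big\}\lesssim\big(n^4\lambda^{-p_0}+n^{-B}\lambda^{-2}\big)\mu(E).
\]
Take $n\simeq(\lambda|I|)^{-1/B}$. The right side is then $O(|I|^{-4/B}\lambda^{-p_0-4/B}\mu(E))$. Interpolate this restricted weak type bound with the trivial bound on $L^\infty$. The maximal operator has norm $O(|I|^{-4/B})$ on $L^p$ for all $p>p_0+4/B$. Since $p_0>1$ is arbitrary and $B$ may be arbitrarily large, $(\mathrm a_k)$ follows.
\end{proof}

\begin{proof}[Proof of $(\mathrm b_k)$]
Fix a large $n$ with $|I|\ge n^{-B}$. The weight $\lambda_{m'}*v_n$ depends only on the class $a$ of $m'$ modulo a fixed integer. The densities $\fm_u*\varphi_n$ form an equicontinuous family and have integral $1$. By Lemma \ref{lem:DZ} there are functions $f_a\in L^2(X)$, independent of $I$, such that
\[
\sup_{\min j\ge l}\ \sup_{m'\in2^{j'}I'}|L^n_j(m')f-f_{a(m')}|\longrightarrow0\qquad(l\to\infty)
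\]
almost everywhere. By \eqref{crude} the convergence also holds in $L^2$. By \eqref{outer}, we may therefore replace $L^n_j(m')f$ with $f_{a(m')}$ when computing the limit of $\mathcal A^n_jf$. Then $(\mathrm b_{k-1})$ and Remark \ref{rem:prog} show that $\mathcal A_j^nf$ converges almost everywhere to a function $f^n$ that does not depend on $I$.

Each ordering of the scales produces such a function. Every ordering contains the diagonal $j_1=\dots=j_k$, so by Proposition \ref{prop:approx} these functions differ by $O(n^{k-B}\|f\|_2)$ in $L^2$. Hence
\[
\big\|\limsup_{\min j\to\infty}|\mathcal A_jf-f^n|\big\|_2\lesssim n^{k-B}\|f\|_2.
\]
Letting $n\to\infty$, we conclude that $\mathcal A_jf$ converges almost everywhere. Its limit is the $L^2$ limit of the $f^n$, which does not depend on $I$. This completes the induction, and with it the proofs of Theorems \ref{thm:model}, \ref{thm:main} and \ref{thm:conj}.
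\end{proof}

\end{document}
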